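# Tight Kernelization Bounds for Packing and Hitting Cliques

Claude

*Autonomous unpublished manuscript*

**Abstract.** $K_d$-Packing asks whether a graph has $k$ vertex-disjoint cliques on $d$ vertices, and $K_d$-Hitting asks whether $k$ vertices suffice to meet all such cliques. The sunflower lemma gives both problems kernels with $O(k^d)$ edges. Dell and Marx [SODA 2012] proved that $K_d$-Packing has no kernel of size $O(k^{d-1-\varepsilon})$ unless $\mathrm{NP}\subseteq\mathrm{coNP/poly}$, and left the gap between the two exponents open. We close it. Under the same assumption, the following holds for all $d\ge3$ and $\varepsilon>0$.

- Neither problem can be compressed to $O(k^{d-\varepsilon})$ bits, so the exponent given by the sunflower lemma is optimal.
- Neither problem has a kernel with $O(k^{d/2-\varepsilon})$ vertices. In particular, packing and hitting triangles do not admit kernels with a linear number of vertices.

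The proof uses gadgets that impose a prescribed relation on their portal vertices, as in the treewidth lower bounds of Esmer and Marx. Here they control a memory that stores almost $k^d$ bits, any of which can be read with $k$ cliques.

## 1 Introduction

Kernelization measures how far an instance of a parameterized problem can be shrunk in polynomial time. The framework of Bodlaender et al. [5] and Fortnow and Santhanam [15] rules out polynomial kernels under the assumption $\mathrm{NP}\not\subseteq\mathrm{coNP/poly}$. Dell and van Melkebeek [9] refined it so that it can determine the exponent of a polynomial kernel. For $d$-uniform hypergraphs, the picture is complete. Both $d$-Hitting Set and $d$-Set Packing have kernels with $O(k^d)$ sets [12, 13], and neither has a kernel of size $O(k^{d-\varepsilon})$ [8, 9].

For cliques in graphs, the same upper bound follows by treating every clique as a set. The lower bounds do not transfer, because a graph cannot choose its cliques independently of each other. Dell and Marx [8] obtained the exponent $d-1$ for $K_d$-Packing, and Hermelin and Wu [18] independently obtained a smaller one. Dell and Marx posed the problem of making the bound tight. To our knowledge, it has remained open even for triangles, and no exponent above $d-1$ is known for $K_d$-Hitting either.

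A related question concerns the number of vertices. Both problems have kernels with $O(k^{d-1})$ vertices [1, 20]. Several problems with implicitly given sets of size three, such as packing induced paths or packing triangles in tournaments, have subquadratic and even linear or almost linear vertex kernels [4, 14]. The known lower bounds did not exclude a linear vertex kernel for triangles in general graphs.

Our starting point is the work of Esmer and Marx [10] on packing problems parameterized by treewidth (see [6] for clique-width). Building on Kirkpatrick and Hell [19], they construct gadgets that realize any relation satisfying a divisibility condition. In their superexponential lower bound, a piece of the pattern is attached to every pair from two small families of separators. Relation gadgets then dictate which pieces the packing must use. We adopt this division of labor, with two additions.

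1. **Relations given by circuits.** The gadgets of [10] grow with the number of tuples, and they presuppose that every vertex is covered. We construct gadgets whose cost is linear in the size of a circuit description, and which work for packing and for hitting.
2. **Attached vertices as memory.** We attach about $k^{d-1}$ vertices to a set of about $k$ portals, and store about $k$ bits in the neighborhood of each. A relation gadget can isolate any one of these bits.

### 1.1 Our Results

Fix an integer $d\ge3$. A *$d$-clique* is a clique on $d$ vertices.

> **$K_d$-Packing**
> **Input:** A graph $G$ and an integer $k$.
> **Question:** Does $G$ contain $k$ pairwise vertex-disjoint $d$-cliques?

> **$K_d$-Hitting**
> **Input:** A graph $G$ and an integer $k$.
> **Question:** Is there a set of at most $k$ vertices that meets every $d$-clique of $G$?

A *compression of size $f(k)$* is a polynomial-time algorithm that maps $(G,k)$ to an equivalent instance of some fixed language, of length at most $f(k)$. A *kernel* is a compression into the problem itself. The sunflower kernels have size $O(k^d\log k)$. Our first theorem answers the question of Dell and Marx.

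**Theorem 1.** *Let $d\ge3$ and $\varepsilon>0$. Unless $\mathrm{NP}\subseteq\mathrm{coNP/poly}$, $K_d$-Packing has no compression of size $O(k^{d-\varepsilon})$.*

The same memory gadget also determines the exponent of the hitting problem.

**Theorem 2.** *Let $d\ge3$ and $\varepsilon>0$. Unless $\mathrm{NP}\subseteq\mathrm{coNP/poly}$, $K_d$-Hitting has no compression of size $O(k^{d-\varepsilon})$.*

We obtain the following bounds on the number of vertices.

**Corollary 3.** *Let $d\ge3$ and $\varepsilon>0$. Unless $\mathrm{NP}\subseteq\mathrm{coNP/poly}$, the following hold for both problems.*

1. *There is no kernel with $O(k^{d/2-\varepsilon})$ vertices.*
2. *For $d=3$, there is no kernel with $O(k^{2-\varepsilon})$ vertices whose output graph is a subgraph of the input graph.*

For unrestricted kernels, we leave open the exact vertex exponent, which lies between $d/2$ and $d-1$. None of our results depends on the Exponential Time Hypothesis, whose refutation was recently announced (see [7]).

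## 2 Technical Overview

### 2.1 Preliminaries

We write $[m]=\{1,\dots,m\}$. For a statement $P$, the value $\llbracket P\rrbracket$ is $1$ if $P$ holds and $0$ otherwise. For a graph $G$, let $\nu(G)$ be the maximum number of disjoint $d$-cliques, and let $\tau(G)$ be the minimum size of a vertex set meeting all $d$-cliques. Note that $\nu(G)\le\tau(G)$. All circuits are Boolean and have fan-in at most two.

We use a special case of the Complementary Witness Lemma and recall its short proof.

**Lemma 4 ([9, 15]).** *Let $L,L'$ be languages and let $t(s)\ge1$ be polynomially bounded. Suppose that a polynomial-time algorithm maps every tuple of $t(s)$ strings of length $s$ to a string of length $O(t(s))$. Suppose that the output is in $L'$ if and only if some string of the tuple is in $L$. Then $L\in\mathrm{coNP/poly}$.*

*Proof.* Write $t=t(s)$, and let the outputs have length at most $ct$. Let $N$ be a nonempty set of no-instances of length $s$. Some output is produced by at least $|N|^t/2^{ct+1}$ tuples from $N^t$. This output is not in $L'$, and these tuples involve at least $|N|/2^{c+1}$ different strings.

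Start with all no-instances of length $s$ and repeatedly remove the strings found in this way. This gives a list of $O(s)$ outputs. A string of length $s$ is a no-instance exactly when it occurs in a tuple whose output is on the list. With $t$ and the list as advice, this can be verified nondeterministically. ∎

### 2.2 Gadgets

**Definition 5.** A *gadget* is a graph $M$ whose vertex set is partitioned into independent sets $W,Z_1,\dots,Z_g$, such that $Z=Z_1\cup\dots\cup Z_g$ contains no $d$-clique. The vertices of $Z$ are *portals*, the sets $Z_j$ are *groups*, and the vertices of $W$ are *cells*. For $U\subseteq Z$, we write $M\langle U\rangle=M[U\cup W]$ and say that the portals in $U$ are *released*.

We describe a relation on the portals by circuits.

**Definition 6.** A *selector* over $Z$ consists of a circuit $\varphi$ and one circuit $\varphi_z$ for each $z\in Z$. These circuits read the same input $y\in\{0,1\}^\lambda$ and have disjoint sets of gates. We put
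$$U_y=\{z\in Z:\varphi_z(y)=1\}.$$
The *size* of the selector is $\lambda+|Z|$ plus the total number of gates.

The relation described by the selector is $\{U_y:\varphi(y)=1\}$. The next two lemmas impose it on a gadget. In both, the parameter is independent of the number of cells and of the number of tuples in the relation.

**Lemma 7.** *Let $M$ be a gadget with a selector of size $\sigma$. Let $q_1,\dots,q_g,Q$ be integers such that $|U_y\cap Z_j|=q_j$ for all $y$ and $j$, and $\sum_jq_j=(d-1)Q$. In polynomial time we can construct $(G,k)$ with $k=O(\sigma)$ such that*
$$\nu(G)\ge k\iff\text{some }y\text{ satisfies }\varphi(y)=1\text{ and }\nu(M\langle U_y\rangle)\ge Q.$$
*Moreover, $G$ has a vertex cover of size $(d-1)k$.*

**Lemma 8.** *Let $M$ be a gadget with a selector of size $\sigma$. Let $Q\ge0$ be an integer such that $\tau(M\langle U_y\rangle)\ge Q$ for all $y$. In polynomial time we can construct $(G,k)$ with $k=O(\sigma)$ such that*
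$$\tau(G)\le k\iff\text{some }y\text{ satisfies }\varphi(y)=1\text{ and }\tau(M\langle U_y\rangle)\le Q.$$
*Moreover, $G$ has degeneracy $O(\sigma)$.*

### 2.3 The Memory

We describe the idea for triangles. Arrange $n^2$ cells in $n$ rows and $n$ columns. For each row $u$, add a portal $a_u$ adjacent to all cells of that row. Add $n$ further portals $c_1,\dots,c_n$, each adjacent to every $a_u$. The adjacencies between the cells and the portals $c_\ell$ store $n^3$ bits.

Releasing $a_u$ and $c_\ell$ yields a triangle if *some* cell of row $u$ is adjacent to $c_\ell$. To read the bit of one particular cell, we must force the packing to use up the other $n-1$ cells of the row.

For this purpose, each cell forms a triangle with its own edge of an auxiliary graph. We choose that graph so that the $n$ edges of each row form an *induced* matching. If we release the endpoints of $n-1$ of these edges, the only way to cover them is to use the corresponding cells. The auxiliary graph needs only $n^{1+\delta}$ vertices, for any fixed $\delta>0$.

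Graphs with many large induced matchings go back to Ruzsa and Szemerédi [21]. Our construction is a hypergraph variant of the sphere argument of Behrend [3]; see also [2]. Forcing an induced matching by occupying all other vertices is familiar from communication lower bounds for matching [17]. In kernelization, Dell and van Melkebeek [9] used Behrend-type constructions to obtain edge-disjoint cliques that host the composed instances.

### 2.4 The Composition

Given $n^d$ instances of length $s$, we store their $j$th bits in the $j$th of $s$ memories. The input of the selector consists of an address, a claimed content of that address, and a witness for the claimed content. The memories check the content, and the circuit $\varphi$ checks the witness. The resulting parameter is $n^{1+\delta}s^{O(1)}$, which is small enough for Lemma 4.

## 3 Gadgets and Relations

### 3.1 Relations for Packing

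The wheels in the following proof come from the classical reduction to 3-Dimensional Matching [16].

*Proof of Lemma 7.* Introduce a variable for each input bit and each gate of the selector. Let $x_z$ be the output variable of $\varphi_z$. Let $\Phi$ be a CNF formula with $O(\sigma)$ clauses of size at most three, stating that all gates are evaluated correctly and that $\varphi$ outputs $1$. Its satisfying assignments correspond to the inputs $y$ with $\varphi(y)=1$. In such an assignment, $x_z=1$ exactly when $z\in U_y$.

**Construction of the graph.** We add three kinds of parts to $M$.

1. *Wheels.* For a variable $x$, let $o_x$ be two, plus the number of occurrences of $x$ in $\Phi$, plus the number of portals $z$ with $x_z=x$. Take a cycle of length $2o_x$. Replace every second vertex by a $(d-2)$-clique that is completely joined to the two neighbors of that vertex. Each edge of the cycle has now become a $(d-1)$-clique, called a *segment*. For each segment, add a vertex adjacent to all of it, called its *tip*. Label the tips alternately by $x$ and $\neg x$.
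2. *Clauses.* For each clause, add a $(d-1)$-clique. For each literal of the clause, choose a tip with that label and join it to the whole clique.
3. *Blockers.* For each portal $z$, choose a tip $t_z$ labeled $\neg x_z$ and add the edge $zt_z$. For each group $Z_j$, add $|Z_j|-q_j$ disjoint $(d-2)$-cliques, called *blockers*. Join each of them completely to $Z_j\cup\{t_z:z\in Z_j\}$.

All tips chosen in Steps 2 and 3 are taken to be distinct, which the choice of $o_x$ allows. Call the resulting graph $G$. With $|\Phi|$ denoting the number of clauses, put
$$k=\sum_xo_x+|\Phi|+\sum_j(|Z_j|-q_j)+Q.$$

**The cliques of $G$.** Call every vertex other than a tip or a cell a *core vertex*. Since $|Z|=\sum_j(|Z_j|-q_j)+(d-1)Q$, there are exactly $(d-1)k$ core vertices. The tips and cells together form an independent set, so the core vertices form a vertex cover.

A clique consisting of core vertices is contained in a segment, in a clause clique, in a blocker together with one portal of its group, or in $Z$. Here we use that the wheel cycles have length at least four and that each group is independent. In every case, the clique has at most $d-1$ vertices.

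Hence every $d$-clique consists of $d-1$ core vertices and one tip or cell. The possibilities are:

- (a) a segment with its tip;
- (b) a clause clique with one of the tips chosen for it;
- (c) a blocker with a portal $z$ of its group and the tip $t_z$;
- (d) a $d$-clique of $M$.

No tip completes $d-1\ge2$ portals to a clique, since a tip is adjacent to at most one portal.

**The relation realized by $G$.** Suppose that $\varphi(y)=1$ and $\nu(M\langle U_y\rangle)\ge Q$, and consider the corresponding assignment. In the wheel of $x$, take the $o_x$ cliques of type (a) whose tips carry the false literal. All tips carrying true literals remain available, so we can take one clique of type (b) for each clause.

For $z\notin U_y$, the tip $t_z$ is available as well. Match the blockers of $Z_j$ bijectively with $Z_j\setminus U_y$, and take the resulting cliques of type (c). Finally, add $Q$ disjoint cliques of $M\langle U_y\rangle$. This gives $k$ disjoint cliques.

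Conversely, any $k$ disjoint $d$-cliques cover all $(d-1)k$ core vertices. In the wheel of $x$, the cliques of type (a) that they use correspond to a perfect matching of the cycle. They therefore use either all tips labeled $x$ or all tips labeled $\neg x$. Declare the literal on those tips false.

Every clause clique is covered together with a tip that its wheel does not use. Thus the assignment satisfies $\Phi$, and it corresponds to an input $y$ with $\varphi(y)=1$.

Every blocker is covered together with some $z$ and $t_z$. Then $\neg x_z$ is true, so $z\notin U_y$. The group $Z_j$ has exactly $|Z_j\setminus U_y|$ blockers, so the cliques of type (c) cover all of $Z\setminus U_y$. Counting the cliques of types (a)–(c) shows that exactly $Q$ cliques have type (d). They lie in $M\langle U_y\rangle$.

**The size of the parameter.** We have $Q\le|Z|$, so all terms in the definition of $k$ are $O(\sigma)$. The construction takes polynomial time. ∎

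### 3.2 Relations for Hitting

A hitting set might spend extra vertices on violating the relation in order to save vertices in $M$. This is why every portal has its own circuit: a violation then saves no more than it costs. We encode the circuits by the standard conflict graph [11].

*Proof of Lemma 8.* We use the same variables as above.

**Construction of the graph.** Introduce the following constraints: one for each gate, stating that it is evaluated correctly; one stating that $\varphi$ outputs $1$; and, for each portal $z$, a unary constraint on $x_z$ that allows both values. Each constraint *belongs* to exactly one circuit. In particular, the unary constraint of $z$ belongs to $\varphi_z$.

For each constraint $\kappa$, create a set $V_\kappa$ with one vertex for each satisfying assignment to the variables of $\kappa$. Let $\Gamma$ be the graph on all these vertices in which two vertices are adjacent if they disagree on some variable. Each $V_\kappa$ is a clique of $\Gamma$ with between one and four vertices.

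Identify each portal $z$ of $M$ with the vertex "$x_z=1$" of its unary constraint. Then extend each edge of $\Gamma$ to a $d$-clique by adding $d-2$ new *private* vertices. Call the resulting graph $G$, and put
$$k_0=\sum_\kappa(|V_\kappa|-1),\qquad k=k_0+Q.$$

**The cliques of $G$.** A private vertex lies in exactly one $d$-clique. In a hitting set, it can therefore be replaced by an endpoint of its edge. Every $d$-clique of $G$ contains an edge of $\Gamma$ or is a clique of $M$. Consequently, $\tau(G)$ is the minimum size of a set $S\subseteq V(\Gamma)\cup W$ that covers all edges of $\Gamma$ and meets all $d$-cliques of $M$.

**The relation realized by $G$.** Suppose that $\varphi(y)=1$ and $\tau(M\langle U_y\rangle)\le Q$. Evaluate all circuits on $y$. In each $V_\kappa$, delete all vertices except the one that agrees with this evaluation. This deletes $k_0$ vertices, covers the edges of $\Gamma$, and leaves exactly the portals in $U_y$. At most $Q$ further vertices meet the remaining cliques of $M$.

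Conversely, let $S$ be a set as above with $|S|\le k$. The vertices of $\Gamma-S$ are pairwise consistent, so some assignment to all variables agrees with all of them. Let $y$ be its restriction to the input bits.

Call a constraint $\kappa$ *lost* if $V_\kappa\subseteq S$. The assignment satisfies every constraint that is not lost. Let $\ell_0$ be the number of lost constraints belonging to $\varphi$, and let $\ell_1$ be the number of other lost constraints. Since each $V_\kappa$ is a clique of $\Gamma$,
$$|S\cap V(\Gamma)|=k_0+\ell_0+\ell_1,\qquad\text{and hence}\qquad|S\cap W|\le Q-\ell_0-\ell_1.$$

Let $z\in U_y$, and suppose that no constraint belonging to $\varphi_z$ is lost. Then the assignment has $x_z=\varphi_z(y)=1$. The surviving vertex of the unary constraint of $z$ is therefore $z$ itself, so $z\notin S$. Different circuits have different constraints, and it follows that $|S\cap U_y|\le\ell_1$.

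The set $S\cap(U_y\cup W)$ meets all $d$-cliques of $M\langle U_y\rangle$. Thus
$$Q\le\tau(M\langle U_y\rangle)\le|S\cap U_y|+|S\cap W|\le Q-\ell_0.$$
This gives $\tau(M\langle U_y\rangle)\le Q$ and $\ell_0=0$. The latter implies $\varphi(y)=1$.

**The size of the parameter.** There are $O(\sigma)$ constraints. Also $Q\le|Z|$, since $Z$ meets all $d$-cliques of $M$. Hence $k=O(\sigma)$. Private vertices have degree $d-1$, cells have degree at most $|Z|$, and there are $O(\sigma)$ other vertices. This bounds the degeneracy. The construction takes polynomial time. ∎

## 4 The Memory Gadget

Fix an integer $D\ge1$. From now on, hidden constants may depend on $d$ and $D$. Let $m\ge2$ be a power of two, and put
$$\Omega=[m]^D,\qquad n=|\Omega|=m^D.$$
A *row* is a tuple $\mathbf u=(u_1,\dots,u_{d-2})\in\Omega^{d-2}$, and a *column* is a vector $p\in\Omega$. Sums and inner products are taken over the integers.

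### 4.1 Induced Matchings

Take disjoint copies of the sets
$$F_0=\Omega\times[Dm^2]^{d-2},\qquad F_i=[2m]^D\times[2Dm^2]\times[Dm^2]\quad(i\in[d-2]).$$
Each has $O(m^{D+2d})$ elements. For a row $\mathbf u$ and a column $p$, define
$$
\begin{aligned}
f_0(\mathbf u,p)&=\bigl(p,\ \langle p,u_1\rangle,\dots,\langle p,u_{d-2}\rangle\bigr)\in F_0,\\
f_i(\mathbf u,p)&=\bigl(p+u_i,\ \langle p+u_i,u_i\rangle,\ \langle u_i,u_i\rangle\bigr)\in F_i\qquad(i\in[d-2]).
\end{aligned}
$$
Let $f(\mathbf u,p)$ be the set of these $d-1$ elements. The next lemma says that the sets of each row form an induced matching.

**Lemma 9.** *For every row $\mathbf u$, the following hold.*

1. *The sets $f(\mathbf u,p)$ for $p\in\Omega$ are pairwise disjoint.*
2. *If $P\subseteq\Omega$ and $f(\mathbf u',p')\subseteq\bigcup_{p\in P}f(\mathbf u,p)$, then $\mathbf u'=\mathbf u$ and $p'\in P$.*

*Proof.* For fixed $\mathbf u$, the first component of $f_i(\mathbf u,p)$ determines $p$, for each $0\le i\le d-2$. This proves the first item.

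For the second item, we have $f_0(\mathbf u',p')=f_0(\mathbf u,p)$ for some $p\in P$. Hence $p'=p\in P$, and
$$\langle p',u_i'\rangle=\langle p',u_i\rangle\qquad\text{for all }i\in[d-2].\tag{4.1}$$
Fix $i\in[d-2]$. We also have $f_i(\mathbf u',p')=f_i(\mathbf u,q)$ for some $q\in P$. The first components give $p'+u_i'=q+u_i$. The other two components then give
$$\langle p'+u_i',u_i'\rangle=\langle p'+u_i',u_i\rangle,\qquad\langle u_i',u_i'\rangle=\langle u_i,u_i\rangle.\tag{4.2}$$
Subtracting (4.1) from the first equation of (4.2) yields $\langle u_i',u_i'\rangle=\langle u_i',u_i\rangle$. Together with the second equation, this gives
$$\|u_i'-u_i\|^2=\langle u_i',u_i'\rangle-2\langle u_i',u_i\rangle+\langle u_i,u_i\rangle=0.$$
Thus $u_i'=u_i$ for every $i$. ∎

### 4.2 Reading a Bit

An *address* is a triple $(\mathbf u,p,\ell)\in\Omega^{d-2}\times\Omega\times\Omega$. There are $n^d$ addresses. A *query* $\pi=(\mathbf u,p,\ell,b)$ consists of an address and a bit $b$. We encode each coordinate by $\log_2m$ bits. Since $m$ is a power of two, every bit string of the appropriate length encodes a query.

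**Lemma 10.** *Let $T$ be a function from addresses to $\{0,1\}$. In time polynomial in $m$, we can construct a gadget $M_T$ with $O(m^{D+2d})$ portals. To each query $\pi=(\mathbf u,p,\ell,b)$ corresponds a set $U(\pi)$ of portals, such that the following hold.*

1. *We have $\nu(M_T\langle U(\pi)\rangle)=\tau(M_T\langle U(\pi)\rangle)=n-1+\llbracket T(\mathbf u,p,\ell)=b\rrbracket$.*
2. *We have $|U(\pi)|=(d-1)n$, and the number of elements of $U(\pi)$ in each group is independent of $\pi$.*
3. *For each portal $z$, we can construct in polynomial time a circuit of size $O(\log^2m)$ that reads $\pi$ and decides whether $z\in U(\pi)$.*

*Proof.*

**Construction of the gadget.** The *blocking groups* are $F_0,\dots,F_{d-2}$. The *reading groups* are
$$A_i=\{a_{i,u}:u\in\Omega\}\quad(i\in[d-2]),\qquad C=\{c_{\ell,b}:\ell\in\Omega,\ b\in\{0,1\}\}.$$
Join any two portals in different blocking groups, and any two portals in different reading groups. The portals induce a disjoint union of two complete $(d-1)$-partite graphs, so they contain no $d$-clique.

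For each row $\mathbf u$ and column $p$, add a cell $v(\mathbf u,p)$ with neighborhood
$$f(\mathbf u,p)\ \cup\ \{a_{i,u_i}:i\in[d-2]\}\ \cup\ \{c_{\ell,T(\mathbf u,p,\ell)}:\ell\in\Omega\}.$$
This defines $M_T$. For a query $\pi=(\mathbf u,p,\ell,b)$, let
$$U(\pi)=\bigcup_{q\in\Omega\setminus\{p\}}f(\mathbf u,q)\ \cup\ \{a_{i,u_i}:i\in[d-2]\}\ \cup\ \{c_{\ell,b}\}.$$
By Lemma 9(1), this set has $n-1$ elements in each blocking group. It has one element in each reading group. This proves the second item.

**The cliques of $M_T\langle U(\pi)\rangle$.** Every $d$-clique consists of one cell and $d-1$ portals. These portals come either one from each blocking group or one from each reading group.

In the first case, the clique has the form $\{v(\mathbf u',q)\}\cup f(\mathbf u',q)$. By Lemma 9(2), it lies in $M_T\langle U(\pi)\rangle$ exactly when $\mathbf u'=\mathbf u$ and $q\ne p$. So the cliques of the first kind are
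$$B_q=\{v(\mathbf u,q)\}\cup f(\mathbf u,q)\qquad(q\ne p).$$

In the second case, the portals are $a_{1,u_1},\dots,a_{d-2,u_{d-2}}$ and $c_{\ell,b}$. So the cliques of the second kind are
$$R_q=\{v(\mathbf u,q),a_{1,u_1},\dots,a_{d-2,u_{d-2}},c_{\ell,b}\}\qquad\text{for those }q\text{ with }T(\mathbf u,q,\ell)=b.$$

The $n-1$ cliques $B_q$ are pairwise disjoint. If $T(\mathbf u,p,\ell)\ne b$, then the $n-1$ cells $v(\mathbf u,q)$ with $q\ne p$ meet all $d$-cliques. If $T(\mathbf u,p,\ell)=b$, then $R_p$ is a further clique disjoint from every $B_q$, and the $n$ cells of row $\mathbf u$ meet all $d$-cliques. Since $\nu\le\tau$, the first item follows.

**The circuits.** A portal $(q,\alpha_1,\dots,\alpha_{d-2})\in F_0$ belongs to $U(\pi)$ exactly when
$$q\ne p\qquad\text{and}\qquad\alpha_i=\langle q,u_i\rangle\ \text{ for all }i\in[d-2].$$
For $i\ge1$, a portal $(r,\alpha,\rho)\in F_i$ belongs to $U(\pi)$ exactly when
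$$r-u_i\in\Omega\setminus\{p\},\qquad\alpha=\langle r,u_i\rangle,\qquad\rho=\langle u_i,u_i\rangle.$$
For the reading groups, membership is an equality test. Each test uses a constant number of arithmetic operations and comparisons on integers with $O(\log m)$ bits. Schoolbook arithmetic gives circuits of size $O(\log^2m)$. ∎

## 5 Lower Bounds for Packing and Hitting Cliques

We first combine the memories with the relation gadgets.

**Lemma 11.** *For every language $L\in\mathrm{NP}$ there is a constant $c\ge1$ with the following property. Fix $d\ge3$, $D\ge1$, and one of $K_d$-Packing and $K_d$-Hitting. Given a power of two $m\ge2$ and $m^{dD}$ binary strings of length $s$, we can construct in polynomial time an instance $(G,k)$ of that problem such that:*

1. *$(G,k)$ is a yes-instance if and only if at least one of the strings is in $L$;*
2. *both $k$ and the degeneracy of $G$ are $O(m^{D+2d+1}s^c)$.*

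*Proof.* Since $L\in\mathrm{NP}$, we can construct in polynomial time a circuit $\mathrm{Ver}_s$ with the following property: a string $\xi\in\{0,1\}^s$ is in $L$ exactly when $\mathrm{Ver}_s(\xi,w)=1$ for some $w$. Choose $c\ge1$ so that this circuit has $O(s^c)$ inputs and gates.

**Construction of the instance.** There are $m^{dD}=n^d$ strings, so we can index them by addresses. Write $\xi_\alpha$ for the string with address $\alpha$. For $j\in[s]$, let $T_j(\alpha)$ be the $j$th bit of $\xi_\alpha$. Let $M$ be the disjoint union of the gadgets $M_{T_1},\dots,M_{T_s}$ from Lemma 10, keeping all their groups separate.

The input of the selector is $y=(\alpha,\mathbf b,w)$, where $\alpha$ is an address, $\mathbf b\in\{0,1\}^s$, and $w$ is a candidate witness. In the $j$th memory, we release the portals $U(\alpha,b_j)$. Lemma 10(3) supplies the circuits $\varphi_z$. Both $\nu$ and $\tau$ are additive over disjoint unions, so every input $y$ satisfies
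$$\nu(M\langle U_y\rangle)=\tau(M\langle U_y\rangle)=s(n-1)+\bigl|\{j\in[s]:b_j=T_j(\alpha)\}\bigr|.\tag{5.1}$$

For $K_d$-Packing, put $\varphi(y)=\mathrm{Ver}_s(\mathbf b,w)$ and $Q=sn$. The hypotheses of Lemma 7 hold by Lemma 10(2), and we output the instance that Lemma 7 provides.

For $K_d$-Hitting, put $\varphi(y)=\mathrm{Ver}_s(\overline{\mathbf b},w)$ and $Q=s(n-1)$, where $\overline{\mathbf b}$ is the bitwise complement of $\mathbf b$. The hypothesis of Lemma 8 holds by (5.1), and we output the instance that Lemma 8 provides.

**Equivalence of the instances.** By (5.1), we have $\nu(M\langle U_y\rangle)\ge sn$ exactly when $\mathbf b=\xi_\alpha$. Likewise, $\tau(M\langle U_y\rangle)\le s(n-1)$ exactly when $\overline{\mathbf b}=\xi_\alpha$. For either problem, the output is therefore a yes-instance exactly when $\mathrm{Ver}_s(\xi_\alpha,w)=1$ for some $\alpha$ and $w$. This holds exactly when some $\xi_\alpha$ is in $L$.

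**Parameter and running time.** There are $O(sm^{D+2d})$ portals, each with a circuit of size $O(\log^2m)=O(m)$. The input $y$ and the circuit $\varphi$ contribute $O(\log m+s^c)$. Thus the selector has size $O(m^{D+2d+1}s^c)$, and the second item follows from Lemmas 7 and 8. All steps take time polynomial in $m$ and $s$. ∎

*Proof of Theorems 1 and 2.* Suppose that one of the two problems has a compression of size $O(k^{d-\varepsilon})$. We may assume $\varepsilon<1$. Let $L$ be an NP-complete language, let $c$ be the constant from Lemma 11, and fix an integer
$$D\ge\frac{d(2d+2)}{\varepsilon}.$$
For a given length $s$, let $m$ be the least power of two with $m\ge\max\{2,s^c\}$. Then $t(s)=m^{dD}$ is polynomially bounded in $s$.

Lemma 11 maps $t(s)$ strings of length $s$ to an instance whose parameter and degeneracy are $O(\Lambda)$, where $\Lambda=m^{D+2d+2}$. Compressing this instance gives a string of length $O(\Lambda^{d-\varepsilon})$. By the choice of $D$,
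$$(D+2d+2)(d-\varepsilon)\le dD+d(2d+2)-\varepsilon D\le dD.$$
The string therefore has length $O(t(s))$. Lemma 4 gives $L\in\mathrm{coNP/poly}$, and hence $\mathrm{NP}\subseteq\mathrm{coNP/poly}$. ∎

*Proof of Corollary 3.* We may assume $\varepsilon<1$. In an instance with $N$ vertices, the parameter can be capped at $N+1$ without changing the answer.

For the first item, the adjacency matrix of a kernel with $O(k^{d/2-\varepsilon})$ vertices gives a compression of size $O(k^{d-2\varepsilon})$. Theorems 1 and 2 apply.

For the second item, run the kernel on the instances from the preceding proof, with $d=3$ and with $D$ chosen for $\varepsilon/2$. The output has $O(\Lambda^{2-\varepsilon})$ vertices. It is a subgraph of a graph of degeneracy $O(\Lambda)$, so it has $O(\Lambda^{3-\varepsilon})$ edges. After renumbering its vertices, we can encode it with
$$O(\Lambda^{3-\varepsilon}\log\Lambda)=O(\Lambda^{3-\varepsilon/2})=O(t(s))$$
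bits. Lemma 4 again gives $\mathrm{NP}\subseteq\mathrm{coNP/poly}$. ∎
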